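\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[cm]{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\SF}{\mathsf{SF}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ol}{\overline}
\newcommand{\cdef}[1]{\textsf{#1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Gal}{Gal}

\title{Frobenius distributions of hyperelliptic curves of large genus\\ over a fixed finite field}
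\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a finite field of odd order. We prove that for almost all hyperelliptic curves of large genus $g$, one can discard $o(g)$ Frobenius angles so that any $\sqrt g$ of the others, together with $\pi$, are linearly independent over $\QQ$. We also prove that the Serre--Frobenius group of the Jacobian has average dimension at least $(1/3-o(1))g$. It follows that for almost all of these curves the Frobenius traces over the extensions of the base field obey a Gaussian law, and Chebyshev's bias dissipates. The proofs combine a formula for the Frobenius polynomial modulo $4$ with the action of wild inertia at $2$ on its roots.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be an odd prime power, and let $\HH_n$ be the set of monic squarefree polynomials of degree $n$ in $\FF_q[x]$. For $D\in\HH_3$, the equation $y^2=D(x)$ defines an elliptic curve. Unless this curve is supersingular, the powers of its normalized Frobenius eigenvalue are dense in the circle, and its point counts over the fields $\FF_{q^r}$ follow the arcsine law.

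For general $D\in\HH_n$, the same equation defines a curve of genus $g=\lfloor (n-1)/2\rfloor$. Its Jacobian $J_D$ has Frobenius eigenvalues $\alpha_1,\ol\alpha_1,\dots,\alpha_g,\ol\alpha_g$. Writing $u_j=\alpha_j/\sqrt q$, the curve has $q^r+1-q^{r/2}x_r$ points over $\FF_{q^r}$, where
\begin{equation}\label{eq:traces}
x_r=\sum_{j=1}^g (u_j^r+\ol u_j^{\,r}).
\end{equation}
The behavior of this sequence depends on the multiplicative relations among the $u_j$. These are recorded by a group that Arango-Pi\~neros, Bhamidipati and Sankar \cite{ABS} introduced, and classified for $g\le 3$.

\begin{defn}[\cite{ABS}]
The \cdef{Serre--Frobenius group} $\SF(J_D)$ is the closed subgroup of $\UU(1)^g$ generated by $(u_1,\dots,u_g)$. Its dimension $\delta_D$, which is the rank of $\langle u_1,\dots,u_g\rangle$, is the \cdef{angle rank}.
\end{defn}

The equality $\SF(J_D)=\UU(1)^g$ is the function field form of the linear independence hypothesis for zeros of $L$-functions. It can fail: the curves $y^2=x^{q^a}-x$ have angle rank zero. It is known for most $D$ when $q$ is very large compared with $g$ \cite{Kow,BDKL}. The closer analogue of quadratic Dirichlet $L$-functions is the opposite regime, in which \emph{$q$ is fixed and $n\to\infty$}, and this is the regime we study. A property holds for \cdef{almost all} $D$ if it holds for a proportion of $\HH_n$ tending to $1$. We write $\mult(\alpha_j)$ for the multiplicity of $\alpha_j$ as an eigenvalue.

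\begin{theorem}[Independence]\label{thm:indep}
For almost all $D$, there is a set $E\subset\{1,\dots,g\}$ with
\[
\sum_{j\in E}\mult(\alpha_j)=o(g)
\]
and the following property. If $J\subset\{1,\dots,g\}\smallsetminus E$ and $|J|\le\sqrt g$, then the numbers $u_j$ with $j\in J$ are multiplicatively independent. Equivalently, the projection $\SF(J_D)\to\UU(1)^J$ is surjective.
\end{theorem}

No bound is imposed on the exponents in a relation. Our second result also excludes relations of arbitrary length, for a part of the spectrum determined by the factorization of $D$. Let $\odd(d)$ be the largest odd divisor of $d$.

\begin{theorem}[Angle rank]\label{thm:rank}
For almost all $D$,
\begin{equation}\label{eq:rank}
\delta_D\ \ge\ \frac12\sum_{P\mid D}\bigl(\deg P-\odd(\deg P)\bigr)-o(g),
\end{equation}
where $P$ runs over the prime factors of $D$. In particular:
\begin{enumerate}
\item The average of $\delta_D$ over $\HH_n$ is at least $(1/3-o(1))g$.
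\item If $\omega(n)\to\infty$, then $\delta_D\ge g/\omega(n)$ for almost all $D$.
\item For fixed $0<\eta<1$, the proportion of $D$ with $\delta_D\ge(1-\eta)g$ is at least $\eta^2/32-o(1)$.
\end{enumerate}
\end{theorem}

One expects that $\delta_D=g$ for almost all $D$. We do not prove this; Remark \ref{rmk:limit} explains where the method stops.

\subsection{Application to distributions of Frobenius traces}

Theorem \ref{thm:indep} can replace the full independence hypothesis in two of its main applications. Let $\nu_D$ be the limiting distribution of the sequence $(x_r/\sqrt{2g})_{r\ge1}$.

\begin{theorem}[Gaussian law]\label{thm:clt}
For almost all $D$,
\[
\sup_{t\in\mathbf R}\left|\nu_D\bigl((-\infty,t]\bigr)-\frac1{\sqrt{2\pi}}\int_{-\infty}^te^{-s^2/2}\,\mathrm ds\right|=o(1).
\]
\end{theorem}

\begin{coro}[Chebyshev's bias]\label{cor:bias}
Consider the integers $r$ such that, among the primes of $\FF_q[x]$ of degree at most $r$, more are inert than split in $\FF_q(x,\sqrt D)$. For almost all $D$, the upper and lower densities of these integers are both $1/2+o(1)$. The same holds for primes of degree exactly $r$.
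\end{coro}

\subsection{Relation to other work}

\subsubsection{Large base fields}
Ahmadi and Shparlinski \cite{AS} determined the distribution of \eqref{eq:traces} under the assumption $\delta_D=g$. Cha \cite{Cha} showed, under the same kind of assumption, that biases dissipate as the conductor grows. Kowalski \cite{Kow}, building on Chavdarov \cite{Chav}, verified the assumption for most curves in one-parameter families as $q\to\infty$. Bailleul, Devin, Keliher and Li \cite{BDKL} treated all of $\HH_n$: for fixed $g$ and fixed characteristic, the exceptional proportion is $O(q^{-1/(4g^2+2g+4)}\log q)$. Such bounds give no information when $q$ is fixed and $g$ grows. For square $q$, the same authors bound the proportion of complete biases by $O(q^{-1/276})$, uniformly in $n$. By Corollary \ref{cor:bias}, this proportion tends to zero with $n$.

\subsubsection{Fixed base fields}
Bui and Florea \cite{BF} used pair correlation to show that about two thirds of the zeros, or more, are simple. Theorem \ref{thm:indep} gives the proportion $1-o(1)$. Faifman and Rudnick \cite{FR} proved a Gaussian law for the number of angles in an arc. There the curve is the random variable, whereas Theorem \ref{thm:clt} concerns one curve at a time.

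The idea of controlling zeros through torsion in the Jacobian appears in work of Ellenberg, Li and Shusterman \cite{ELS} on non-vanishing at a given point. Koymans, Pagano and Shusterman \cite{KPS} have since proved central non-vanishing for almost all imaginary quadratic characters. We know of no earlier work giving, for almost all $D$ with $q$ fixed, either a Gaussian law for \eqref{eq:traces} or an angle rank of nearly linear size.

\subsubsection{Congruences and spins}
The Frobenius polynomial of $J_D$ modulo $2$ is classical; see \cite[Proposition 2.4]{CDF}. Our formula modulo $4$ is in the spirit of R\'edei's computation of $4$-ranks. It reflects the fact that $J_D[4]$ is governed by square roots of differences of roots of $D$ \cite{Yel}. We call the resulting symbols \emph{spins}, by analogy with those of Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}.

\subsection{Outline}
Section \ref{sec:mod4} expresses the Frobenius polynomial modulo $4$ in terms of spins, and splits its roots into $2$-adic clusters. Section \ref{sec:prelim} shows that the spins of a random prime rarely satisfy many conditions at once. Section \ref{sec:relations} uses inertia at $2$ to turn a multiplicative relation into such conditions. The main theorems are deduced in Section \ref{sec:proofs}.

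\subsection{Notation}
The letters $P,Q$ denote monic irreducible polynomials. We write $d=\deg P=me$, with $m$ a power of $2$ and $e$ odd. Likewise $D=\prod P_i$ and $d_i=m_ie_i$. The \cdef{degree} of an element of $\ol\FF_2$ is its degree over $\FF_2$. Probabilities $\PP$ and expectations $\EE$ refer to uniform measures.

Let $W$ be the ring of Witt vectors of $\ol\FF_2$, let $K=W[1/2]$, and let $I=\Gal(\ol K/K)$. Fix an embedding $\ol\QQ\subset\ol K$. The valuation $v$ on $\ol K$ satisfies $v(2)=1$ and has maximal ideal $\mm$. We identify $\ol\FF_2^\times$ with the roots of unity of odd order in $W$.

\section{Frobenius polynomials modulo 4}\label{sec:mod4}

\subsection{Background on quadratic $L$-functions}
Using the Jacobi symbol, put
\[
L_D(T)=\prod_Q\left(1-\left(\tfrac QD\right)T^{\deg Q}\right)^{-1}.
\]
By quadratic reciprocity and the theory of zeta functions of curves \cite{Ros}, this is a polynomial of degree $n-1$. Its zeros are $\pm1/\alpha_j$ and $\pm1/\ol\alpha_j$, with the common sign $(-1)^{n(q-1)/2}$, together with a trivial zero at $1$ if $n$ is even. All of them are $2$-adic units. The nontrivial zeros are paired by $\beta\mapsto1/(q\beta)$.

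The $2$-adic logarithm on the units of $\ol K$ commutes with $I$, and its kernel consists of the roots of unity. For a nontrivial zero $\beta$, set
\[
\lambda(\beta)=\log\beta+\tfrac12\log q .
\]
Then $\lambda(\pm1/\alpha_j)=-\log u_j$ and $\lambda(1/(q\beta))=-\lambda(\beta)$. Thus a collection of the $u_j$ is multiplicatively independent exactly when the corresponding values of $\lambda$ are linearly independent over $\QQ$.

\subsection{Spins}

\begin{defn}
Let $P$ have degree $d$, let $\theta\in\FF_{q^d}$ be a root of $P$, and let $\chi$ be the quadratic character of $\FF_{q^d}$. For nonzero $N\in\ZZ/d\ZZ$, the \cdef{spin} $s_P(N)\in\{0,1\}$ is defined by
\[
(-1)^{s_P(N)}=\chi(\theta^{q^N}-\theta).
\]
We put $s_P(0)=0$. With $h=\lfloor(d-1)/2\rfloor$, the \cdef{spin vector} of $P$ is $\mathbf s_P=(s_P(1),\dots,s_P(h))\in\FF_2^h$.
\end{defn}

Since $\chi$ is Galois invariant, we have $(-1)^{s_P(-N)}=\chi(-1)(-1)^{s_P(N)}$ for $N\ne0$. If $d$ is even, then $z=\theta^{q^{d/2}}-\theta$ satisfies $z^{q^{d/2}-1}=-1$, so $s_P(d/2)\equiv(q^{d/2}+1)/2\bmod 2$. The spin vector therefore determines all the spins.

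\begin{prop}\label{prop:mod4}
There are $a_i\in\{0,1\}$, depending on $D$, such that
\[
(1-qT)L_D(T)\equiv\prod_i\bigl(1-T^{d_i}+2S_i(T)\bigr)\pmod 4,
\qquad
S_i(T)=a_iT^{d_i}+\sum_{0<N<d_i}s_{P_i}(N)T^N .
\]
\end{prop}

\begin{proof}
Comparing with $\prod_Q(1-T^{\deg Q})^{-1}=(1-qT)^{-1}$ gives
\[
(1-qT)L_D(T)=\prod_i(1-T^{d_i})\prod_{(Q/D)=-1}\frac{1-T^{\deg Q}}{1+T^{\deg Q}} .
\]
We have $(1-X)/(1+X)\equiv1+2(X+X^2+\cdots)\bmod 4$. So the last product is congruent to $1+2\sum_{N\ge1}b_NT^N$, where $b_N$ counts the $Q$ with $\deg Q\mid N$ and $(Q/D)=-1$. Hence
\[
(-1)^{b_N}=\prod_i\left(\frac{M_N}{P_i}\right),\qquad M_N=\frac{x^{q^N}-x}{\prod_{d_j\mid N}P_j}.
\]
If $d_i\nmid N$, the $i$-th factor equals $(-1)^{s_{P_i}(N)}\prod_{d_j\mid N}(P_j/P_i)$. If $d_i\mid N$, differentiation shows that $(x^{q^N}-x)/P_i\equiv-1/P_i'\bmod P_i$. The $i$-th factor is then $(-P_i'/P_i)\prod_{j\neq i,\,d_j\mid N}(P_j/P_i)$.

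Define $a_j$ by $(-1)^{a_j}=(-P_j'/P_j)\prod_{i\ne j}(P_j/P_i)$. We obtain $b_N\equiv\sum_is_{P_i}(N)+\sum_{d_j\mid N}a_j\bmod2$. In other words, $\sum b_NT^N\equiv\sum_iS_i(T)/(1-T^{d_i})\bmod 2$, which gives the result.
\end{proof}

\begin{example}
Let $D$ be irreducible of degree $2$, so that $L_D(T)=1-T$. Both $s_D(1)$ and $a_1$ are congruent to $(q+1)/2$ modulo $2$. The proposition then reads $(1-qT)(1-T)\equiv1+(q+1)T+qT^2\bmod4$.
\end{example}

\subsection{Clusters}
By Proposition \ref{prop:mod4}, the number of zeros of $(1-qT)L_D(T)$ that reduce to $\zeta\in\ol\FF_2^\times$, counted with multiplicity, is
\[
w(\zeta)=\sum_{i\,:\,\zeta^{d_i}=1}m_i .
\]
Suppose that $\zeta\ne1$ and that exactly one index $i$ occurs in this sum. We call $P=P_i$ the \cdef{owner} of $\zeta$, and drop the index $i$. The \cdef{cluster} $R_\zeta$ consists of the $m$ zeros reducing to $\zeta$. They are all nontrivial zeros of $L_D$. Define elements of $\ol\FF_2$ by
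\[
A(\zeta)=\sum_{N}s_P(N)\zeta^N,\qquad
B(\zeta)=\sum_{N\text{ odd}}s_P(N)\zeta^N,\qquad
C(\zeta)=\sum_{m\mid N}s_P(N)\zeta^N,
\]
where $0<N<d$ in each sum. We use $B(\zeta)$ only when $d$ is even, and in that case we put
\[
c_0(\zeta)=A(\zeta)+a,\qquad c_1(\zeta)=B(\zeta)+m/2 .
\]

\begin{lemma}\label{lem:local}
Let $f_\zeta(y)=\prod_{\beta\in R_\zeta}(1+y-\beta/\zeta)\in W[y]$.
\begin{enumerate}[label=(\alph*)]
\item We have $f_\zeta\equiv y^m\bmod2$. If $m\ge2$, its constant and linear coefficients are congruent to $2c_0(\zeta)$ and $2c_1(\zeta)$ modulo $4$.
\item We have $\frac12\sum_{\beta\in R_\zeta}\lambda(\beta)\in W$, and its reduction lies in $C(\zeta)+C(\zeta)^2+\FF_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $z=1+y$, and substitute $T=\zeta z$ in Proposition \ref{prop:mod4}. The factors belonging to primes other than $P$ are units of $W[[y]]$. So is $V=(1-z^d)/(1-z^m)$, and $V\equiv e\bmod (z^m-1)$. Let
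\[
r(z)=a+\sum_{0<N<d}s_P(N)\zeta^Nz^{(N\bmod m)},
\]
a polynomial of degree less than $m$. Then $S(\zeta z)/V\equiv r(z)+(z^m-1)U\bmod 2$ for some $U\in W[[y]]$. It follows that
\[
1-z^d+2S(\zeta z)\equiv-V\cdot(1+2U)\cdot\bigl(z^m-1+2r(z)\bigr)\pmod4 .
\]
Uniqueness in the Weierstrass preparation theorem over $W/4W$ now gives
\[
f_\zeta(y)\equiv(1+y)^m-1+2r(1+y)\pmod 4 .
\]
Modulo $2$ we have $r(1)=A(\zeta)+a$, and $r'(1)=B(\zeta)$ if $m$ is even. This proves (a).

Evaluating at $y=-1$ gives $\prod_\beta(\beta/\zeta)=\pm(1+2x)$, with $x\in W$ reducing to $C(\zeta)+a$. Part (b) follows, because $\log(1+2x)\equiv2(x+x^2)\bmod4$ and $\log q\in4\ZZ_2$.
\end{proof}

\section{Preliminary results}\label{sec:prelim}

\subsection{The spins of a random prime}
In this subsection, $P$ is a random prime of degree $d\ge3$. Weil's bound controls every spin except the last few. We sum over all possible values of those. Each one costs a factor $2$ and gains a factor $q\ge3$.

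\begin{lemma}\label{lem:weil}
If $\emptyset\ne J\subset\{1,\dots,j\}$ and $j\le h$, then $\bigl|\EE(-1)^{\sum_{N\in J}s_P(N)}\bigr|\le5q^{j-d/2}$.
\end{lemma}

\begin{proof}
The polynomial $G=\prod_{N\in J}(x^{q^N}-x)$ has at most $\frac32q^j$ distinct roots. It is not a square, since its roots of degree $\max J$ over $\FF_q$ are simple. Weil's bound \cite[Theorem 5.41]{LN} gives
\[
\Bigl|\sum_{\theta\in\FF_{q^d}}\chi(G(\theta))\Bigr|\le\tfrac32q^{j+d/2}.
\]
At most $2q^{d/2}\le q^d/2$ elements fail to generate $\FF_{q^d}$ over $\FF_q$. The average of $\chi(G(\theta))$ over the generators is therefore at most $(3q^j+4)q^{-d/2}$ in absolute value.
\end{proof}

\begin{prop}\label{prop:anti}
Let $\Phi$ be an $\FF_2$-affine map on $\FF_2^h$ whose image has $2^b$ elements. If $Y$ is a subset of the image with $|Y|\le2^{b/2}$, then
\[
\PP\bigl(\Phi(\mathbf s_P)\in Y\bigr)\le7\cdot2^{-b/50}.
\]
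\end{prop}

\begin{proof}
Write the indicator function of $\Phi^{-1}(Y)$ as $\varphi(\mathbf s)=\sum_J\widehat\varphi(J)(-1)^{\sum_{N\in J}s_N}$. We have $\widehat\varphi(\emptyset)=|Y|2^{-b}\le2^{-b/2}$. At most $2^b$ coefficients are nonzero, so Cauchy--Schwarz and Parseval give $\sum_J|\widehat\varphi(J)|\le|Y|^{1/2}\le2^{b/4}$.

Let $t=\lceil0.47b\rceil\le h$. Summing $\varphi$ over all values of the last $t$ coordinates yields
\[
\varphi(\mathbf s)\le2^t\sum_{J\subset\{1,\dots,h-t\}}\widehat\varphi(J)(-1)^{\sum_{N\in J}s_N}.
\]
By Lemma \ref{lem:weil} and $q\ge3$,
\[
\EE\,\varphi(\mathbf s_P)\le2^t\bigl(2^{-b/2}+5\cdot2^{b/4}q^{-t}\bigr)\le2\cdot2^{-0.03b}+5\cdot2^{b/4}(2/3)^{0.47b}.
\]
Since $0.47\log_2(3/2)>0.27$, this is at most $7\cdot2^{-b/50}$.
\end{proof}

\subsection{Sums of roots of unity}
Let $Z\subset\ol\FF_2^\times$ be a set of $e$-th roots of unity that is disjoint from $Z^{-1}$. Put $Z^\pm=Z\cup Z^{-1}$ and
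\[
\gamma_Z(N)=\sum_{\zeta\in Z^\pm}\zeta^N,\qquad
\Gamma_Z=\operatorname{span}_{\FF_2}\{\gamma_Z(N):N\in\ZZ\},\qquad b(Z)=\dim\Gamma_Z .
\]

\begin{lemma}\label{lem:image}
Let $\mathcal N=-\mathcal N$ be a residue class modulo a divisor of $m$. Then
\[
\sum_{\zeta\in Z}\ \sum_{0<N<d,\ N\in\mathcal N}s_P(N)\zeta^N=\Phi(\mathbf s_P),
\]
where $\Phi$ is an affine map, independent of $P$, whose image is a coset of $\Gamma_Z$. It involves only the coordinates indexed by $\mathcal N$.
\end{lemma}

\begin{proof}
Pairing $N$ with $d-N$ expresses the sum as a constant plus $\sum_{N\in\mathcal N,\,1\le N\le h}s_P(N)\gamma_Z(N)$. The function $\gamma_Z$ is even and has period $e$. It vanishes at multiples of $e$, hence at $0$, and at $d/2$ if $d$ is even. Since $\mathcal N$ meets every class modulo $e$, the coefficients that appear span $\Gamma_Z$.
\end{proof}

Proposition \ref{prop:anti} is weak when $b(Z)$ is small. The next lemma shows that few sets $Z$ have this defect. It uses the uniqueness principle behind the Berlekamp--Massey algorithm.

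\begin{lemma}\label{lem:count}
Consider the sets $Z$ as above with $|Z|\le k$ whose elements all have degree at least $F$.
\begin{enumerate}[label=(\alph*)]
\item If $Z\neq\emptyset$, then $b(Z)\ge F/(2|Z|)$.
\item For an integer $b\ge1$, those with $b(Z)\le b$ give rise to at most $(e+1)^{6kb/F}$ sets $Z^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $b(Z)\le b$. Since $\gamma_Z(2N)=\gamma_Z(N)^2$, squaring is an automorphism of $\Gamma_Z$. Multiplying its characteristic polynomial by a power of $X+1$, we find $p_0,\dots,p_b\in\FF_2$ with $p_0=p_b=1$ and $\sum_jp_j\gamma_Z(2^jN)=0$ for all $N$. Linear independence of characters gives
\[
\sum_jp_j\mathbf 1_{Z^\pm}(\xi^{1/2^j})=0\quad\text{in }\FF_2,\qquad\text{for all }\xi\in\ol\FF_2^\times.
\]
So along each orbit of squaring, $\mathbf 1_{Z^\pm}$ is a periodic sequence satisfying a linear recurrence of order $b$.

Consider an orbit of length $f\ge F$ that contains $\ell\ge1$ points of $Z^\pm$. The sequence cannot have $b$ consecutive zeros, so $\ell b\ge f$. This proves (a). It also shows that $Z^\pm$ meets at most $2kb/F$ orbits.

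By averaging, some window of $2b$ consecutive terms of this sequence contains at most $2b\ell/F$ ones. For each orbit meeting $Z^\pm$, record the starting point of such a window and the points of $Z^\pm$ in it. These data determine $Z^\pm$. Indeed, the difference of two periodic sequences with recurrences of order $b$ has a recurrence of order $2b$, so it vanishes if $2b$ consecutive terms do. We have recorded two sets of $e$-th roots of unity, of sizes at most $2kb/F$ and $4kb/F$. This proves (b).
\end{proof}

\subsection{Admissible roots of unity}
From now on, fix $0<\varepsilon<1$ and put
\[
k=\sqrt n,\qquad F=\sqrt n\,(\log n)^2 .
\]

\begin{defn}
An element $\zeta\in\ol\FF_2^\times$ is \cdef{admissible} for $D$ if it has degree at least $F$ and has an owner of degree at least $\varepsilon n$. We put
\[
\Delta(D)=\sum_{\zeta\text{ not admissible}}w(\zeta)^2 .
\]
\end{defn}

Admissibility depends only on the degrees $d_i$, and is preserved by squaring and inversion. To bound $\Delta(D)$ we use a theorem of Kurlberg and Pomerance \cite[Theorem 1(1)]{KP}: if $\epsilon(x)\to0$, then the order $\ord_e(2)$ of $2$ modulo $e$ is at least $e^{1/2+\epsilon(e)}$ for all but $o(x)$ odd integers $e\le x$.

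\begin{lemma}\label{lem:delta}
We have $\limsup_{n\to\infty}\EE\sqrt{\Delta(D)/n}\ll\sqrt\varepsilon$, with an absolute implied constant.
\end{lemma}

\begin{proof}
For $d=me<\varepsilon n$, let $\ell(d)=e$. For $d\ge\varepsilon n$, let $\ell(d)$ be the number of $e$-th roots of unity of degree less than $F$. The triangle inequality in $\ell^2$ gives
\begin{equation}\label{eq:delta}
\sqrt{\Delta(D)}\le\sum_im_i\sqrt{\ell(d_i)}+\sum_{i\ne j}m_i\sqrt{\gcd(e_i,e_j)} .
\end{equation}
Recall that $|\HH_n|=q^n(1-1/q)$ for $n\geq 2$. So a given monic $M$ divides $D$ with probability at most $\frac32q^{-\deg M}$. There are at most $q^d/d$ primes of degree $d$. Hence the second sum in \eqref{eq:delta} has expectation
\[
\ll\log n\sum_{e,e'\le n}\frac{\gcd(e,e')}{ee'}\ll(\log n)^4 .
\]
The first sum has expectation at most $\frac32\sum_m\Sigma_m$, where $m$ runs over the powers of $2$ and
\[
\Sigma_m=\sum_{e\le n/m,\ e\text{ odd}}\frac{\sqrt{\ell(me)}}e\le2\sqrt{n/m}.
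\]
By dominated convergence, it suffices to show that $\Sigma_m\le2\sqrt{\varepsilon n/m}+o(\sqrt n)$ for each fixed $m$.

The terms with $me<\varepsilon n$ contribute at most $2\sqrt{\varepsilon n/m}$. All but $o(n)$ of the remaining $e$ have at most $(\log n)^2$ divisors and satisfy $\ord_e(2)\ge\sqrt e(\log e)^6$. The exceptions contribute $o(\sqrt n)$. For the others, a root of unity of order $e'\mid e$ has degree $\ord_{e'}(2)\ge(e'/e)\ord_e(2)$. For large $n$, this is at least $F$ whenever $e'\ge e/(\log n)^3$. Therefore $\ell(me)\le e/\log n$, and these terms also contribute $o(\sqrt n)$.
\end{proof}

\section{Multiplicative relations}\label{sec:relations}

\subsection{Generic polynomials}
For each multiset of degrees $\{d_i\}$, fix a set $Z_0$ containing one element of each pair $\{\zeta,\zeta^{-1}\}$ of admissible roots of unity. Their owners number at most $1/\varepsilon$.

\begin{defn}
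We call $D$ \cdef{generic} if the following conditions hold.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} If $\emptyset\ne Z\subset Z_0$ and $|Z|\le k$, then $\sum_{\zeta\in Z}A(\zeta)$ and $\sum_{\zeta\in Z}C(\zeta)$ lie outside $\FF_4$. So does $\sum_{\zeta\in Z}B(\zeta)$, if all the owners involved have even degree.
\item\label{G2} If $\zeta\in Z_0$ has an owner of even degree, there is no $\iota\in\ol\FF_2$ of degree at most $\sqrt n/\varepsilon$ with $c_1(\zeta)^m=\iota\,c_0(\zeta)^{m-1}$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:generic}
Almost all $D$ are generic.
\end{prop}

\begin{proof}
Condition on the multiset $\{d_i\}$; our bounds are uniform in it. The degree of an owner occurs only once in this multiset. So the owners are independent, and each is uniform among the primes of its degree.

For \ref{G1}, split $Z=\bigsqcup Z_i$ by owner and let $b=\max_ib(Z_i)$. Lemma \ref{lem:count} shows that $b\ge(\log n)^2/2$. It also shows that, for large $n$, the number of $Z$ with a given $b$ is at most
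\[
(n+1)^{6kb/(\varepsilon F)}\le2^{b/100}.
\]
Fix $Z$, and condition on every owner except one for which $b(Z_i)=b$. By Lemma \ref{lem:image}, each of the three sums is an affine function of the remaining spin vector, with an image of size $2^b$. By Proposition \ref{prop:anti}, it lies in $\FF_4$ with probability at most $7\cdot2^{-b/50}$. Thus \ref{G1} fails with probability at most $21\sum_{b\ge(\log n)^2/2}2^{-b/100}=o(1)$.

For \ref{G2}, fix $\zeta$, $\iota$ and a value $a\in\FF_2$. Let $f=b(\{\zeta\})$, so that $f\ge F/2$. Apply Lemma \ref{lem:image} to the even $N$ and to the odd $N$ separately. It shows that $(A(\zeta),B(\zeta))$ is an affine function of $\mathbf s_P$ whose image is a coset of $\Gamma_{\{\zeta\}}\times\Gamma_{\{\zeta\}}$, of size $2^{2f}$. Since $m$ is a power of $2$, the equation
\[
(B(\zeta)+m/2)^m=\iota\,(A(\zeta)+a)^{m-1}
\]
determines $B(\zeta)$ from $A(\zeta)$. It therefore has at most $2^f$ solutions in that image. By Proposition \ref{prop:anti}, it holds with probability at most $7\cdot2^{-F/50}$. There are at most $4n\cdot2^{\sqrt n/\varepsilon}$ triples $(\zeta,\iota,a)$, and $\sqrt n=o(F)$. So \ref{G2} fails with probability $o(1)$.
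\end{proof}

\subsection{The action of inertia}
For the rest of this section, $D$ is generic. The group $I$ permutes each cluster $R_\zeta$. For $\beta\in R_\zeta$, put $y_\beta=\beta/\zeta-1$; these are the roots of $f_\zeta$. If $\zeta\in Z_0$ and $m\ge2$, then $c_0(\zeta)$ and $c_1(\zeta)$ are nonzero by \ref{G1}.

\begin{lemma}\label{lem:inertia}
Let $\zeta\in Z_0$, and suppose that $m\ge2$.
\begin{enumerate}[label=(\alph*)]
\item The polynomial $f_\zeta$ is Eisenstein. If $y\neq y'$ are roots of $f_\zeta$, then
\[
y^m/2\equiv c_0(\zeta)\quad\text{and}\quad(y'-y)^{m-1}/2\equiv c_1(\zeta)\pmod\mm .
\]
\item The group $I$ acts $2$-transitively on $R_\zeta$, through a quotient of order $m(m-1)$ with a normal Sylow $2$-subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:local}(a), $f_\zeta$ is Eisenstein. This gives $v(y)=1/m$ and the first congruence. The differences $y'-y$ are the roots of $f_\zeta(y+X)/X$, which is monic of degree $m-1$. Its other coefficients are divisible by $2$, and its constant term satisfies $f_\zeta'(y)/2\equiv c_1(\zeta)\bmod\mm$. Hence $v(y'-y)=1/(m-1)$, and the second congruence holds.

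The value group of $K(y)$ is $\frac1m\ZZ$, so $f_\zeta(y+X)/X$ is irreducible over $K(y)$. This proves $2$-transitivity. The extension $K(y,y')/K(y)$ has odd degree $m-1$ and the residue field is algebraically closed, so the extension is cyclic. Thus $K(y,y')$ is the splitting field of $f_\zeta$. The wild inertia subgroup of its Galois group over $K$ is a normal Sylow $2$-subgroup.
\end{proof}

Let $\QQ[R_\zeta]$ be the permutation representation of $I$ on $R_\zeta$, and let $V_\zeta$ be its subspace of vectors with coordinate sum zero. For $m\ge2$, the representation $V_\zeta$ is nontrivial and absolutely irreducible, by $2$-transitivity.

\begin{lemma}\label{lem:iso}
Let $\zeta_1,\dots,\zeta_r\in Z_0$ be distinct, and suppose that the $V_{\zeta_j}$ are nonzero and isomorphic.
\begin{enumerate}[label=(\alph*)]
\item There are $\beta_j\in R_{\zeta_j}$ that all have the same stabilizer in $I$.
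\item Put $y_j=y_{\beta_j}$. If $\sigma\in I$ lies outside this stabilizer and $\rho_j=\sigma y_j-y_j$, then $\rho_j/\rho_1\equiv y_j/y_1\bmod\mm$.
\item We have $r\le k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The representations have the same dimension $m-1$ and the same kernel. So $I$ acts on all the $R_{\zeta_j}$ through one group of order $m(m-1)$. In this group, the point stabilizers are complements to the normal Sylow $2$-subgroup. They are conjugate by the Schur--Zassenhaus theorem, which proves (a).

The $y_j$ are then uniformizers of one field, whose ring of integers is $W[y_1]$. Write $y_j=\sum_{i<m}b_iy_1^i$ with $b_i\in W$ and $b_0\in2W$. Both ratios in (b) are congruent to $b_1$.

Let $\kappa_j\in\ol\FF_2^\times$ be the common reduction of these ratios. Lemma \ref{lem:inertia}(a) gives
\begin{equation}\label{eq:kappa}
\kappa_j^m=c_0(\zeta_j)/c_0(\zeta_1),\qquad\kappa_j^{m-1}=c_1(\zeta_j)/c_1(\zeta_1).
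\end{equation}
Hence $\iota(\zeta)=c_1(\zeta)^m/c_0(\zeta)^{m-1}$ takes a single value $\iota$ at all the $\zeta_j$.

Suppose that $r>k$. Then more than $\varepsilon k$ of the $\zeta_j$ share an owner. We have $\iota(\zeta^2)=\iota(\zeta)^2$, so each conjugate of $\iota$ over $\FF_2$ is attained at more than $\varepsilon k$ roots of unity with that owner. There are at most $n$ such roots in total. Thus $\iota$ has degree at most $n/(\varepsilon k)=\sqrt n/\varepsilon$, contradicting \ref{G2}.
\end{proof}

\begin{prop}\label{prop:main}
Let $R=\bigsqcup_{\zeta\in Z_0}R_\zeta$, and suppose that $\sum_{\beta\in R}n_\beta\lambda(\beta)=0$ with $n_\beta\in\QQ$.
\begin{enumerate}[label=(\alph*)]
\item The coefficients $n_\beta$ are constant on each cluster.
\item If they are not all zero, they are nonzero on more than $k$ clusters.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The linear extension $\lambda\colon\QQ[R]\to\ol K$ is $I$-equivariant. Its kernel is therefore the sum of its intersections with the isotypic components of $\QQ[R]$. The trivial component consists of the vectors that are constant on each cluster.

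Suppose that the kernel meets another component $V_{\zeta_1}\oplus\dots\oplus V_{\zeta_r}$ nontrivially. The elements $\beta_j$ of Lemma \ref{lem:iso} identify the $I$-sets $R_{\zeta_j}$, and so identify this component with $V_{\zeta_1}\otimes\QQ^r$. By absolute irreducibility, the kernel contains $V_{\zeta_1}\otimes(n_1,\dots,n_r)$ for some integers $n_j$, not all even. With $\sigma$ as in that lemma, we get $\sum_jn_j(\lambda(\sigma\beta_j)-\lambda(\beta_j))=0$. Hence
\[
\xi=\prod_j\left(\frac{\sigma\beta_j}{\beta_j}\right)^{n_j}=\prod_j\left(1+\frac{\rho_j}{1+y_j}\right)^{n_j}
\]
is a root of unity.

Let $Z=\{\zeta_j:n_j\text{ odd}\}$. This set is nonempty, and $|Z|\le k$ by Lemma \ref{lem:iso}(c). We have $(\xi-1)/\rho_1\equiv\sum_jn_j\kappa_j\bmod\mm$. By \eqref{eq:kappa},
\[
\Bigl(\sum_jn_j\kappa_j\Bigr)^m=c_0(\zeta_1)^{-1}\sum_{\zeta\in Z}c_0(\zeta),
\]
which is nonzero by \ref{G1} for $A$. Thus $v(\xi-1)=v(\rho_1)=1/(m-1)$.

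A root of unity congruent to $1$ has $2$-power order, and one of order $2^i>1$ satisfies $v(\xi-1)=2^{1-i}$. Since $m-1$ is odd, we must have $m=2$ and $\xi=-1$. Lemma \ref{lem:inertia}(a) then gives
\[
1\equiv\frac{\xi-1}2\equiv\sum_j\frac{n_j\rho_j}2\equiv\sum_{\zeta\in Z}c_1(\zeta)\pmod\mm ,
\]
contradicting \ref{G1} for $B$.

(b) Write $n_\zeta$ for the common coefficient on $R_\zeta$. Scale these to be integers, not all even, and let $x=\sum_{n_\zeta\text{ odd}}C(\zeta)$. Lemma \ref{lem:local}(b) gives $x+x^2\in\FF_2$, so $x\in\FF_4$. By \ref{G1}, more than $k$ of the $n_\zeta$ are odd.
\end{proof}

\begin{remark}\label{rmk:limit}
Two kinds of relation escape Proposition \ref{prop:main}. The first involve zeros whose reduction is not admissible. The second are long relations among the products over clusters. These products are fixed by $I$, so inertia cannot separate them. In particular, primes of odd degree, whose clusters are single points, contribute nothing to \eqref{eq:rank}.
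\end{remark}

\section{Serre--Frobenius groups and trace distributions}\label{sec:proofs}

By Lemma \ref{lem:delta} and Markov's inequality, $\Delta(D)\le\sqrt\varepsilon\,n$ outside a proportion $O(\varepsilon^{1/4})+o(1)$ of $\HH_n$. Combine this with Proposition \ref{prop:generic}, and let $\varepsilon=\varepsilon(n)$ tend to zero sufficiently slowly. Then almost all $D$ are generic and satisfy $\Delta(D)=o(n)$.

\subsection{Independence and angle rank}

\begin{proof}[Proof of Theorem \ref{thm:indep}]
Let $E$ be the set of $j$ for which the reduction of $1/\alpha_j$ is not admissible. At most $w(\zeta)$ zeros reduce to $\zeta$, so $\sum_{j\in E}\mult(\alpha_j)\le\Delta(D)=o(g)$.

The pairing $\beta\mapsto1/(q\beta)$ exchanges $R_\zeta$ and $R_{\zeta^{-1}}$. The indices outside $E$ therefore correspond bijectively to the elements of $R$. By Proposition \ref{prop:main}(b), the values of $\lambda$ at any set of at most $k=\sqrt n$ of these elements are linearly independent over $\QQ$.
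\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
By Proposition \ref{prop:main}(a), $\lambda$ is injective on $\bigoplus_{\zeta\in Z_0}V_\zeta$. Also $d_i-e_i=\sum_{\zeta^{e_i}=1}(m_i-1)$. Hence
\[
\delta_D\ge\sum_{\zeta\in Z_0}(w(\zeta)-1)\ge\frac12\sum_i(d_i-e_i)-\frac12\Delta(D),
\]
which proves \eqref{eq:rank}.

For $d\le n-2$, a given prime of degree $d$ divides $D$ with probability $q^{-d}(1-O(q^{-d}))$. The expected number of prime factors of degree $d$ is thus $(1+o(1))/d$ as $d\to\infty$, uniformly for $n\ge d+2$.

(1) The mean value of $\odd(d)/d$ over the integers is $\sum_{a\ge0}2^{-a-1}2^{-a}=2/3$. So $\sum_i(d_i-e_i)$ has expectation $(1/3+o(1))n$, and the claim follows from \eqref{eq:rank}.

(2) Fix $0<c<1/4$. Let $X$ count the prime factors of $D$ whose degree is even and lies in $[cn,n/4]$. Then $\EE X=\frac12\log\frac1{4c}+o(1)$. Two such primes, of degrees $d$ and $d'$, both divide $D$ with probability at most $q^{-d-d'}$. So $X$ has variance at most $\EE X+o(1)$, and $\PP(X=0)\le1/\EE X+o(1)$. When $X>0$, inequality \eqref{eq:rank} gives $\delta_D\ge cn/4-o(n)$. Now let $c\to0$.

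(3) Choose a power $M$ of $2$ with $4/\eta\le M<8/\eta$. Consider prime factors whose degree is a multiple of $M$ in $[(1-\eta/4)n,\,n-2]$. A polynomial $D$ has at most one such factor, and it has one with probability at least $\eta/(4M)-o(1)\ge\eta^2/32-o(1)$. In that case \eqref{eq:rank} gives $\delta_D\ge(1-\eta/4)^2g-o(g)$.
\end{proof}

\subsection{Distribution results}
The powers of $(u_1,\dots,u_g)$ are equidistributed in $\SF(J_D)$ for the Haar measure \cite[Section 2.4]{ABS}. Theorem \ref{thm:clt} is therefore the case $c_j=1$ of the following statement. Uniformity in $t$ is automatic, because the limiting distribution function is continuous.

\begin{prop}\label{prop:clt}
Let $D$ run through a sequence of polynomials satisfying the conclusion of Theorem \ref{thm:indep}, with $g\to\infty$. For each $D$, let $c_1,\dots,c_g$ be complex numbers whose absolute values lie between two fixed positive constants. If $(z_1,\dots,z_g)$ is Haar distributed on $\SF(J_D)$, then
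\[
\Bigl(2\sum_j|c_j|^2\Bigr)^{-1/2}\sum_j2\operatorname{Re}(c_jz_j)
\]
converges in law to the standard Gaussian.
\end{prop}

\begin{proof}
Split the sum as $Y+Y'$, where $Y'$ contains the terms with $j\in E$. Two of the characters $z_j^{\pm1}$ are orthogonal on $\SF(J_D)$ unless the corresponding eigenvalues coincide. Hence $\EE|Y'|^2\ll\sum_{j\in E}\mult(\alpha_j)=o(g)$, and $Y'$ is negligible.

For $\ell\le\sqrt g$, each monomial in $Y^\ell$ involves at most $\sqrt g$ coordinates, all outside $E$. These coordinates are independent and uniform on $\UU(1)$. So $\EE Y^\ell$ equals the $\ell$-th moment of a sum of independent, centered, uniformly bounded variables, of total variance $(2+o(1))\sum_j|c_j|^2$. After normalization, these moments tend to the Gaussian moments. The method of moments completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bias}]
The logarithmic derivative of the zeta function of the curve gives
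\[
r\sum_{\deg Q=r}\left(\tfrac DQ\right)=-q^{r/2}x_r+O(q^{r/2}),
\]
with an absolute implied constant. Summing over degrees, we find that for $r$ large in terms of $D$,
\[
rq^{-r/2}\sum_{\deg Q\le r}\left(\tfrac DQ\right)=-\sum_{j=1}^g2\operatorname{Re}\Bigl(\frac{\alpha_j}{\alpha_j-1}u_j^r\Bigr)+O(1),
\]
again with an absolute constant. Apply Proposition \ref{prop:clt} with $c_j=1$ and with $c_j=\alpha_j/(\alpha_j-1)$. In both cases the normalizing factor has order $\sqrt g$, so the bounded error is negligible. Each sum is therefore negative for a set of $r$ of lower density at least $1/2-o(1)$, and positive for another such set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} O.~Ahmadi and I.~E.~Shparlinski, \emph{On the distribution of the number of points on algebraic curves in extensions of finite fields}, Math. Res. Lett. 17 (2010), 689--699.

\bibitem{ABS} S.~Arango-Pi\~neros, D.~Bhamidipati and S.~Sankar, \emph{Frobenius distributions of low dimensional abelian varieties over finite fields}, arXiv:2306.02237.

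\bibitem{BDKL} A.~Bailleul, L.~Devin, D.~Keliher and W.~Li, \emph{Exceptional biases in counting primes over function fields}, arXiv:2302.13665.

\bibitem{BF} H.~M.~Bui and A.~Florea, \emph{Zeros of quadratic Dirichlet $L$-functions in the hyperelliptic ensemble}, Trans. Amer. Math. Soc. 370 (2018), 8013--8045.

\bibitem{Cha} B.~Cha, \emph{Chebyshev's bias in function fields}, Compos. Math. 144 (2008), 1351--1374.

\bibitem{Chav} N.~Chavdarov, \emph{The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. 87 (1997), 151--180.

\bibitem{CDF} E.~Costa, R.~Donepudi, R.~Fernando, V.~Karemaker, C.~Springer and M.~West, \emph{Restrictions on Weil polynomials of Jacobians of hyperelliptic curves}, arXiv:2002.02067.

\bibitem{ELS} J.~S.~Ellenberg, W.~Li and M.~Shusterman, \emph{Nonvanishing of hyperelliptic zeta functions over finite fields}, Algebra Number Theory 14 (2020), 1895--1909.

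\bibitem{FR} D.~Faifman and Z.~Rudnick, \emph{Statistics of the zeros of zeta functions in families of hyperelliptic curves over a finite field}, arXiv:0803.3534.

\bibitem{FIMR} J.~B.~Friedlander, H.~Iwaniec, B.~Mazur and K.~Rubin, \emph{The spin of prime ideals}, Invent. Math. 193 (2013), 697--749.

\bibitem{Kow} E.~Kowalski, \emph{The large sieve, monodromy and zeta functions of algebraic curves, II: independence of the zeros}, arXiv:0807.2118.

\bibitem{KPS} P.~Koymans, C.~Pagano and M.~Shusterman, \emph{Chowla's non-vanishing conjecture over $\mathbb F_q(T)$}, arXiv:2609.11855.

\bibitem{KP} P.~Kurlberg and C.~Pomerance, \emph{On the period of the linear congruential and power generators}, Acta Arith. 119 (2005), 149--169; arXiv:math/0405120.

\bibitem{LN} R.~Lidl and H.~Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem{Ros} M.~Rosen, \emph{Number Theory in Function Fields}, Springer, 2002.

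\bibitem{Yel} J.~Yelton, \emph{Images of $2$-adic representations associated to hyperelliptic Jacobians}, arXiv:1410.2668.

\end{thebibliography}

\end{document}
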